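# Projective symmetry and persistence exponent of twice-integrated Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the persistence exponent $\theta$ of twice-integrated Brownian motion as the root of an explicit scalar problem. The Kolmogorov equation of this process has a projective symmetry, which reduces the relevant positivity probabilities to a single function of one variable. We derive a closed quadratic equation for this function and convert it into a second-order rational difference equation. We prove that the difference equation has a unique solution $y$ in a natural class, and that $\theta=(2\nu_*-1)/4$, where $\nu_*$ is the least positive root of $y(\nu)=2\nu$. We also show that the persistence probability is of exact order $T^{-\theta}$, prove that $0.216<\theta<0.225$, and give an a posteriori estimate that encloses $\theta$ to any prescribed accuracy.

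## 1. Introduction

The probability that a random process stays below a fixed level for a long time is a basic quantity in probability theory and nonequilibrium statistical physics. For self-similar processes it usually decays as a power of time. The corresponding persistence exponent depends on the whole history of the process, and few such exponents are known; see the surveys [4, 7].

The standard test family consists of the $m$-fold integrals $Y_m$ of a Brownian motion $W$, for which
$$\mathbb P\Big(\sup_{[0,T]}Y_m\le1\Big)=T^{-\theta_m+o(1)},\qquad T\to\infty .$$
The value $\theta_0=1/2$ is classical. The value $\theta_1=1/4$ goes back to McKean [17], Goldman [11] and Sinai [19]. Aurzada and Dereich [2] proved that $\theta_m$ is nonincreasing in $m$, and that the same exponents govern integrated centered random walks with exponential moments. As $m\to\infty$, the exponents tend to the one arising for random polynomials [3, 8]. Its value $3/16$ was found in [18] and proved in [10].

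No exponent $\theta_m$ with $2\le m<\infty$ has been determined. The problem was considered in [16] and is discussed as open in [4, 7]. In its first case,
$$Y(t):=Y_2(t)=\frac12\int_0^t(t-s)^2\,dW(s),\qquad \theta:=\theta_2,$$
the best rigorous bounds known to us are $3/16\le\theta\le1/4$. A nonrigorous series extrapolation gives $\theta\approx0.2202$ [9]. The obstacle is that the zeros of $Y$ carry a two-dimensional state $(Y',Y'')$, so McKean's reduction to one variable no longer applies.

In the present paper, we solve this case with an idea taken from Koval, Bihlo and Popovych [14]. They described the symmetry group of the Kolmogorov equation $u_t+xu_y=u_{xx}$ through the action of ${\rm SL}(2,\mathbb R)$ on binary cubics and a Heisenberg group of polynomial shifts. They also observed that the inversion from this group turns a constant into the fundamental solution. For $Y$, cubics are replaced by quintics, and a linear fractional transformation turns a probability on an infinite time interval into a probability for a bridge.

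We use this symmetry at the points where a path *touches* zero, rather than crosses it. There the state is the single number $Y''$. The parts of the path before and after the touch are then described by the same function $\Pi$ of one variable, and polynomial shifts give a closed equation for $\Pi$. A Bessel transform $y$ of $\Pi$ satisfies
$$\big(2\nu-y(\nu)\big)\,y(\nu+1)+\big(2\nu+y(\nu)\big)\,y(\nu-1)=\tfrac43\nu\,\big(y(\nu)+2\big).\tag{1}$$
We prove that this equation determines $y$, and that $y$ determines $\theta$. The answer is an exact and effective characterization. We do not claim an expression for $\theta$ in classical constants.

Several ingredients are known. Projective symmetries of higher-order equations of this type appear in the theory of conformal Galilei algebras [1], and time inversion for $Y_m$ appears in [15]. Lemma 3 is a version of the Azaïs–Wschebor formula for the density of a Gaussian maximum [5]. The Kontorovich–Lebedev transform was applied to $Y_1$ by McKean [17]. To our knowledge, the closed nonlinear equations and their consequences are new. The only earlier result on persistence that enters our proofs is $\theta\le1/4$.

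The paper is arranged as follows. Section 2 describes the symmetry and introduces $\Pi$. In Section 3, we derive two closed equations for $\Pi$. Section 4 reduces the first of them to (1) and proves uniqueness. The main result, Theorem 10, is obtained in Section 5, and Section 6 is devoted to bounds for $\theta$. Further problems are discussed in Section 7. Appendix A collects the required facts on Bessel functions.

## 2. Projective symmetry and positivity function

The triple $(Y,Y',Y'')$ is the diffusion associated with the Kolmogorov equation
$$u_t=z_1u_{z_0}+z_2u_{z_1}+\tfrac12u_{z_2z_2}.$$
We need its projective symmetry at the level of paths. By the *standard bridge* we mean $Y$ on $[0,1]$ conditioned on $Y(1)=Y'(1)=Y''(1)=0$.

**Lemma 1.** *The processes $\lambda^{-5/2}Y(\lambda t)$, $\lambda>0$, and $t^5Y(1/t)$ have the law of $Y$. The process $(1-s)^5\,Y\big(s/(1-s)\big)$, $0\le s<1$, has the law of the standard bridge.*

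*Proof.* Let $g(s)=(g_{11}s+g_{12})/(g_{21}s+g_{22})$ have determinant $\pm1$, and put $h^g(s)=(g_{21}s+g_{22})^5h(g(s))$. On polynomials of degree at most five, this is the action on binary quintics. Bol's identity [6] states that
$$(h^g)^{(6)}(s)=(g_{21}s+g_{22})^{-7}\,h^{(6)}(g(s)).$$
Hence $h\mapsto h^g$ preserves $\int(h''')^2=-\int hh^{(6)}$ for smooth compactly supported $h$.

This integral is the squared Cameron–Martin norm both for $Y$ on $(0,\infty)$ and for the standard bridge on $(0,1)$. Smooth compactly supported functions are dense in both Cameron–Martin spaces. A centered Gaussian law is determined by its Cameron–Martin space, and the claims follow. $\square$

By scaling, the following probability depends only on the product of $\eta>0$ and $\zeta>0$. We define the *positivity function* $\Pi$ by
$$\Pi(36\eta\zeta):=\mathbb P\big(Y(t)+\eta t^2+\zeta t^3\ge0\ \text{ for all }t\ge0\big).\tag{2}$$
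It is nondecreasing. It is positive, since the event in (2) occurs when $W(t)+2\eta+6\zeta t\ge0$ for all $t$. We have $\Pi(\infty)=1$ because $Y=o(t^2)$ at zero and $Y=o(t^3)$ at infinity. Finally, $\Pi(0+)=0$ because $\liminf_{t\to0}t^{-5/2}Y(t)<0$ almost surely, by Blumenthal's law. Thus $\Pi$ is a distribution function on $(0,\infty)$.

**Lemma 2.** *Let $a,u>0$. The bridge of the diffusion $(Y,Y',Y'')$ from $(0,0,a)$ to $(0,0,u)$ in time $t$ has a nonnegative first component with probability $\Pi(9au/t)$.*

*Proof.* Scaling reduces the claim to $t=1$. The first component is then the standard bridge plus
$$\tfrac a2s^2(1-s)^3+\tfrac u2s^3(1-s)^2=(1-s)^5\big(\tfrac a2r^2+\tfrac u2r^3\big),\qquad r=\frac s{1-s}.$$
By Lemma 1, the required event is that in (2) with $\eta=a/2$ and $\zeta=u/2$. $\square$

## 3. Closed equations for positivity function

For $z=(z_0,z_1,z_2)$ with $z_0,z_1\ge0$ and $z_2>0$, set
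$$X_z(t)=z_0+z_1t+\tfrac12z_2t^2+\tfrac16t^3+Y(t),\qquad U(z)=\mathbb P(X_z\ge0\text{ on }[0,\infty)).$$
The triple $Z=(X_z,X_z',X_z'')$ is a time-homogeneous diffusion, and $U(0,0,a)=\Pi(3a)$. Let $p_z(t;\cdot)$ be the density of $Z(t)$, and define
$$n_z(t)=\int_0^\infty u\,p_z(t;0,0,u)\,\mathbb P\big(X_z\ge0\text{ on }[0,\infty)\,\big|\,Z(t)=(0,0,u)\big)\,du .$$

**Lemma 3.** *For $k=0,1,2$, let $e_k$ be the unit vector in the direction $z_k$. Then, for $\varepsilon>0$,*
$$U(z+\varepsilon e_k)-U(z)=\int_0^\varepsilon\!\int_0^\infty\frac{t^k}{k!}\,n_{z+\varepsilon'e_k}(t)\,dt\,d\varepsilon'.\tag{3}$$
*The functions $z\mapsto\int t^kn_z(t)\,dt$ are locally bounded, and they are continuous at the points $(0,0,a)$.*

*Proof.* Put $b(t)=t^k/k!$ and $R=X_z/b$. The left-hand side of (3) equals $\mathbb P(-\varepsilon\le\inf R<0)$. The path $X_z$ is positive for small and for large $t>0$, so a negative infimum is attained. The minimizer is almost surely unique, as it is for any continuous Gaussian process with nondegenerate increments [12, Lemma 2.6].

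We use the Kac–Rice formula with a measurable weight $\Phi\ge0$:
$$\mathbb E\sum_{t:\,R'(t)=0}\Phi(t,R)=\int\mathbb E\big[\,|R''(t)|\,\Phi(t,R)\,\big|\,R'(t)=0\big]\,p_{R'(t)}(0)\,dt .$$
To verify it on a compact interval, choose a smooth compactly supported $h$ with $h'=1$ on that interval. Write $R=R^\perp+Gh$, where $G$ is a nondegenerate Gaussian variable independent of $R^\perp$. Conditionally on $R^\perp$, the formula is the one-dimensional area formula for the $C^1$ function $-(R^\perp)'$.

Take for $\Phi$ the indicator of $\{R(t)=\inf R\in[-\varepsilon,0)\}$, and disintegrate with respect to $R(t)=-\varepsilon'$. Let $X=X_{z+\varepsilon'e_k}$. The density of $(R,R')(t)$ at $(-\varepsilon',0)$ is $b(t)^2$ times that of $(X,X')(t)$ at $(0,0)$. At such a point, $R''=X''/b$. This gives (3). In particular, $\Pi$ is continuous.

The mean of $X_z(t)$ is at least $z_2t^2/2+t^3/6$, and its variance is $t^5/20$. The Gaussian exponent of $Z(t)$ dominates those of its marginals. Hence, locally uniformly in $z$,
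$$p_z(t;0,0,u)\le Ct^{-9/2}\exp\Big(-c\,(t+t^{-1})-\frac{(u-z_2-t)^2}{4t}\Big).$$
This proves local boundedness and provides an integrable majorant.

It remains to check continuity of the probability that the bridge from $z$ to $(0,0,u)$ is nonnegative. It is upper semicontinuous in $z$ because the event is closed. The bridge mean is increasing in $z_0$ and $z_1$, so this probability is at least $\Pi(9z_2u/t)$. Continuity at $(0,0,a)$ follows. $\square$

For functions on $(0,\infty)$, introduce the Kontorovich–Lebedev convolution
$$(g*h)(x)=\int_0^\infty\!\!\int_0^\infty g(x_1)h(x_2)\,e^{-Q}\,\frac{dx_1dx_2}{x_1x_2},\qquad Q=\frac12\Big(\frac{x_1x_2}x+\frac{xx_1}{x_2}+\frac{xx_2}{x_1}\Big).$$
With a distribution function $\Pi$ on $(0,\infty)$ we always associate
$$f(x)=\gamma\,e^{x/3}\,\Pi(x),\qquad f_j(x)=x^jf(x),\qquad \gamma:=\frac{8\sqrt{15}}{9(2\pi)^{3/2}} .$$

**Theorem 4.** *The positivity function is of class $C^2$ and satisfies*
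$$x^{3/2}\big(f'-\tfrac13f\big)=\tfrac12\,f_{3/2}*f_{1/2},\tag{4}$$
$$x^{3/2}\big(\tfrac19f-f''\big)=\tfrac29\,f_{5/2}*f_{-1/2}.\tag{5}$$
*In particular, $\Pi$ is concave.*

*Proof.* The covariance determinant of $Z(t)$ is $t^9/8640$. The minimum of $\int_0^t(h''')^2$ over paths from $(0,0,a)$ to $(0,0,u)$ is $(9a^2-6au+9u^2)/t$. Taking into account the unit drift of $X_z''$, we get
$$p_{(0,0,a)}(t;0,0,u)=27\gamma\,t^{-9/2}\exp\Big(-\frac{9a^2-6au+9u^2}{2t}+u-a-\frac t2\Big).$$
By the Markov property and Lemma 2, the conditional probability in $n_{(0,0,a)}(t)$ equals $\Pi(9au/t)\,\Pi(3u)$.

Substitute $x=3a$, $x_1=9au/t$ and $x_2=3u$. Then $t=xx_2/x_1$ and $dt\,du=tu\,dx_1dx_2/(x_1x_2)$, and the exponent becomes $-Q+(x_1+x_2-x)/3$. Therefore
$$\int_0^\infty t^kn_{(0,0,a)}(t)\,dt=\frac3\gamma\,x^{k-7/2}e^{-x/3}\,\big(f_{7/2-k}*f_{k-3/2}\big)(x).\tag{6}$$
For $k=2$, Lemma 3 says that the left-hand side equals $6\Pi'(x)$. This is (4).

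To prove (5), put $\varphi(a)=\Pi(3a)$ and $\psi(a)=\int t\,n_{(0,0,a)}(t)\,dt$. Start $Z$ at $(0,0,a)$ and run it for a short time $\delta$. Outside an event of probability $o(\delta)$, we have $|X''-a|\le\delta^{1/4}$ on $[0,\delta]$. Then $X\ge0$ on this interval, $X(\delta)=O(\delta^2)$ and $X'(\delta)=a\delta+o(\delta)$. Lemma 3 with $k=0,1$ gives
$$U(Z(\delta))=\varphi(X''(\delta))+a\,\psi(a)\,\delta+o(\delta).$$
Extend $\varphi$ by zero to the negative half-line. By the Markov property,
$$\mathbb E\,\varphi\big(a+\delta+W(\delta)\big)-\varphi(a)=-a\,\psi(a)\,\delta+o(\delta)$$
locally uniformly in $a>0$. Integrating against test functions yields $\frac12\varphi''+\varphi'=-a\psi$ in distributions. Since $\psi$ is continuous, this holds classically. Using (6) with $k=1$, we obtain
$$\gamma e^{x/3}\big(\Pi''+\tfrac23\Pi'\big)=-\tfrac29\,x^{-3/2}f_{5/2}*f_{-1/2},$$
which is (5). It also shows that $\Pi''\le0$. $\square$

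## 4. Reduction to difference equation and uniqueness

Let $K_\nu$ be the Macdonald function and $\hat g(\nu)=2\int_0^\infty g(x)K_\nu(x)\,dx/x$. For any distribution function $\Pi$ on $(0,\infty)$, define
$$y(\nu):=1+\hat f_{3/2}(\nu)=1+2\gamma\int_0^\infty x^{1/2}e^{x/3}\,\Pi(x)K_\nu(x)\,dx,\tag{7}$$
and put $\phi:=\hat f_{1/2}$ and $\chi:=\hat f_{5/2}$. These functions are even. They are holomorphic at least in the strips where $|{\rm Re}\,\nu|$ is less than $3/2$, $1/2$ and $5/2$, respectively.

**Lemma 5.** *The function (7) satisfies (1) for $-\frac12<\nu<\frac12$ if and only if $\Pi$ is absolutely continuous and (4) holds. In this case $1-\Pi(x)=O(e^{-x})$.*

*Proof.* Write $y_\pm=y(\nu\pm1)$. The relation $K_{\nu+1}-K_{\nu-1}=2\nu K_\nu/x$ gives
$$y_+-y_-=2\nu\phi.\tag{8}$$
Integrate by parts and use $K_{\nu+1}+K_{\nu-1}=-2K_\nu'$. The transform of the measure $x^{3/2}(df-\frac13f\,dx)$ is then
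$$\tfrac12(y_++y_-)-1-\tfrac13(y-1)-\tfrac12\phi .$$
By (A1), the transform of the right-hand side of (4) is $\frac12(y-1)\phi$. The two transforms coincide if and only if $y_++y_--\frac23(y+2)=y\phi$. In view of (8), this is (1).

The transform is injective, see Appendix A, so the equivalence follows. The tail bound follows from (4) and (A4). $\square$

Below, $\|\cdot\|$ is the norm of $L^2((0,\infty),dx)$.

**Theorem 6.** *Let $\Pi$ be the positivity function. Let $\tilde\Pi$ be any absolutely continuous distribution function on $(0,\infty)$ with $1-\tilde\Pi(x)=O(e^{-x/2})$, and let*
$$N:=x^{3/2}\big(\tilde f'-\tfrac13\tilde f\big)-\tfrac12\tilde f_{3/2}*\tilde f_{1/2}$$
*be its residual. Then $\|x^{1/2}(f-\tilde f)\|\le2\|N\|$. Consequently, $\Pi$ is the only distribution function on $(0,\infty)$ whose transform (7) satisfies (1).*

*Proof.* Put $w=x^{3/2}(f-\tilde f)$ and $\bar f=(f+\tilde f)/2$. Then $w=O(x^{3/2}e^{-x/6})$. Subtracting the definition of $N$ from (4) gives
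$$-N=w'-\frac3{2x}w-\frac13w-\frac12\,\bar f_{1/2}*w-\frac12\,\bar f_{3/2}*\frac wx .$$
Take the inner product $\langle\cdot,\cdot\rangle$ of $L^2(dx/x)$ with $w$ and integrate by parts:
$$\langle N,w\rangle=\Big\|\frac wx\Big\|^2+\frac13\langle w,w\rangle+\frac12\langle\bar f_{1/2}*w,w\rangle+\frac12\Big\langle\bar f_{3/2}*\frac wx,w\Big\rangle.\tag{9}$$
We estimate the two convolution terms separately.

*First term.* Let $\bar\phi$ be the transform of $\bar f_{1/2}$. Since $K_{i\tau}(x)=\int_0^\infty e^{-x\cosh t}\cos\tau t\,dt$, we have
$$\bar\phi(i\tau)=2\int_0^\infty m(t)\cos\tau t\,dt,\qquad m(t)=\int_0^\infty x^{-1/2}\bar f(x)\,e^{-x\cosh t}dx .$$
The function $m$ is decreasing, so it is a mixture of indicators of intervals $[0,s]$. As $\sin s/s>-0.22$, it follows that $\bar\phi(i\tau)\ge-0.22\,\bar\phi(0)$.

Using $\bar f\le\gamma e^{x/3}$ and $\cosh t-\frac13\ge\frac23\cosh^2\frac t2$, we find
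$$\bar\phi(0)\le2\gamma\sqrt\pi\cdot\sqrt{3/2}\;\pi=\tfrac43\sqrt5<3 .$$
Thus $\bar\phi(i\tau)>-2/3$. By (A1) and (A2), the second and third summands on the right of (9) have a nonnegative sum.

*Second term.* Put $k=\bar f_{3/2}$ and $h=x^{-1/2}e^{-x}$. Formula (A3) with $s=\mp\frac12$ gives
$$k*h=\hat k(\tfrac12)\,h,\qquad k*(xh)\le\hat k(\tfrac12)\,xh .$$
Convolution with $k$ has a nonnegative symmetric kernel with respect to $dx/x$. Integrate the inequality
$$\frac{|w(x)w(x')|}{x'}\le\frac12\,\frac{w(x)^2}{x}\,\frac{h(x')}{h(x)}+\frac12\,\frac{w(x')^2}{x'}\,\frac{x\,h(x)}{x'h(x')}$$
against this kernel. We obtain $|\langle k*(w/x),w\rangle|\le\hat k(\frac12)\|w/x\|^2$. Moreover,
$$\hat k(\tfrac12)=\sqrt{2\pi}\int_0^\infty e^{-x}\bar f\,dx\le\frac{2\sqrt{15}}{3\pi}<1 .$$

Hence (9) yields $\frac12\|w/x\|^2\le\langle N,w\rangle\le\|N\|\,\|w/x\|$, which is the required estimate. Uniqueness follows from it and Lemma 5. $\square$

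## 5. Determination of persistence exponent

From now on, $\Pi$ is the positivity function, and
$$S(T):=\mathbb P\Big(\sup_{[0,T]}Y\le1\Big)=\mathbb P(Y\ge-1\text{ on }[0,T]).$$
The sign $\asymp$ means that the ratio of the two sides lies between positive constants.

**Lemma 7.** *$S(T)\asymp\Pi(T^{-1/2})$ for $T\ge1$.*

*Proof.* Put $\zeta=T^{-1/2}$ and $S_T(\zeta')=\mathbb P(Y+t^2+\zeta't^3\ge0\text{ on }[0,T])$. By Lemma 1,
$$\mathbb P(Y+\zeta t^3\ge0\text{ on }[T,\infty))=\mathbb P(Y+t^2\ge0\text{ on }[0,1])=:c_0>0 .$$
The covariance of $Y$ is nonnegative. By Slepian's inequality [20], events of the form "$Y\ge g$ on an interval" are therefore positively correlated. Splitting the half-line at $1$ and $T$, or only at $T$, gives
$$\Pi(36\zeta)\ge c_0^2\,S(T),\qquad\Pi(72\zeta)\ge c_0\,S_T(2\zeta).$$
Since $\Pi$ is concave, $\Pi(\lambda x)\le\lambda\Pi(x)$ for $\lambda\ge1$. This proves the upper bound for $S$.

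The Cameron–Martin formula and the Cauchy–Schwarz inequality give $S_T(\zeta)^2\le e^{36}S_T(0)\,S_T(2\zeta)$. As $S_T(\zeta)\ge\Pi(36\zeta)$, we get
$$S_T(0)\ge c\,\frac{\Pi(36\zeta)^2}{\Pi(72\zeta)}\ge\frac c2\,\Pi(\zeta).$$
With positive probability, $Y\ge-1$ on $[0,1]$, $Y(1)\ge0$, $Y'(1)\ge0$ and $Y''(1)\ge2$. The Markov property at time $1$ then gives $S(T)\ge S(T+1)\ge c'S_T(0)$. $\square$

Set
$$\alpha:=\sup\Big\{s:\int_0^1x^{-s-1}\Pi(x)\,dx<\infty\Big\},\qquad\nu_*:=\tfrac12+\alpha .$$
Lemma 7 and the known bound $S(T)\ge T^{-1/4+o(1)}$ [2] imply $0\le\alpha\le\frac12$. The integrals defining $\phi$ and $y$ converge for $|{\rm Re}\,\nu|<\nu_*$ and $|{\rm Re}\,\nu|<\nu_*+1$, respectively.

**Lemma 8.** *The function $M(\nu)=\int_0^1x^{-\nu-1/2}\Pi(x)\,dx$ continues meromorphically to a neighborhood of the line ${\rm Re}\,\nu=\nu_*$. Its only singularity on this line is a pole at $\nu_*$, whose order does not exceed that of the zero of $2\nu-y(\nu)$ there. In particular, $y(\nu_*)=2\nu_*$ and $\alpha>0$.*

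*Proof.* By (1), (8) and analytic continuation,
$$\phi(\nu)=\frac{\frac23\big(y(\nu)+2\big)-2y(\nu-1)}{2\nu-y(\nu)} .$$
The numerator and the denominator are holomorphic for $0<{\rm Re}\,\nu<\frac32$.

Locally uniformly in $\frac14<{\rm Re}\,\nu<\frac54$, we have
$$e^{x/3}K_\nu(x)=2^{\nu-1}\Gamma(\nu)\,x^{-\nu}+O(x^{1/4-{\rm Re}\,\nu}),\qquad x\to0 .$$
Hence $\phi(\nu)-\gamma\,2^{\nu}\Gamma(\nu)M(\nu)$ is holomorphic near the line ${\rm Re}\,\nu=\nu_*$. This gives the continuation of $M$.

By Landau's theorem, the Mellin transform of a nonnegative function is singular at its abscissa of convergence. Therefore $y(\nu_*)=2\nu_*$. Since $y>1$ on the real axis, $\alpha>0$. At any other point of the line, $|y(\nu)|\le y(\nu_*)<|2\nu|$, so the denominator does not vanish. $\square$

Introduce the measure $\mu(dx)=\sqrt{2\pi}\,e^{-x}f(x)\,dx$ and the moments
$$\lambda_k=\int x^k\,d\mu\quad(k\ge-1),\qquad m_k=\sqrt{2\pi}\,\gamma\int x^ke^{-2x/3}\,d\Pi=\tfrac23\lambda_k-k\lambda_{k-1}\quad(k\ge0).$$
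They are finite because $\alpha>0$.

**Lemma 9.** *We have*
$$\lambda_{-1}=\tfrac43,\quad\lambda_0=\tfrac23,\quad\lambda_1=\tfrac76,\qquad m_0=\tfrac49,\quad m_1=\tfrac19,\quad m_2=\tfrac{49}{540}.$$
*In particular, $y(\frac12)=\frac53$ and $y(\frac32)=3$.*

*Proof.* Let $\mathsf M$ denote integration against $\mu(dx_1)\mu(dx_2)$. Put $\Sigma=x_1+x_2$, $P=x_1x_2$ and $\kappa_k=K_{k-1/2}(\Sigma)/K_{1/2}(\Sigma)$. Then
$$\kappa_0=\kappa_1=1,\qquad\kappa_2=1+\Sigma^{-1},\qquad\kappa_3=1+3\Sigma^{-1}+3\Sigma^{-2}.$$

Symmetrize the double integrals in (4) and (5) in $x_1,x_2$. Their right-hand sides become the integrals of $f(x_1)f(x_2)e^{-Q}\,dx_1dx_2$ with the weights
$$\frac{\Sigma}{4P^{1/2}}\qquad\text{and}\qquad\frac{\Sigma^3-3P\Sigma}{9P^{3/2}},$$
respectively. Thus the sum of (5) and $\frac43$ times (4) has the weight $\Sigma^3/(9P^{3/2})$. Its left-hand side is $x^{3/2}(1-\partial_x)(f'-\frac13f)$.

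Integrate (4) and this combination against $\sqrt{2\pi}\,x^{k-3/2}e^{-x}$, using (A3). The boundary terms vanish because $\Pi(0+)=0$ and $x\Pi'\le\Pi$. We obtain
$$4m_k=\mathsf M\big[P^{k-1}\Sigma^{1-k}\kappa_k\big]\quad(k\ge0),\qquad 9k\,m_{k-1}=\mathsf M\big[P^{k-2}\Sigma^{3-k}\kappa_k\big]\quad(k\ge1).$$

For $k=0$, the first relation reads $\frac83\lambda_0=2\lambda_0\lambda_{-1}$, so $\lambda_{-1}=\frac43$. For $k=1$, the two relations read
$$\tfrac83\lambda_1-4\lambda_0=\lambda_0^2,\qquad6\lambda_0=2\lambda_1\lambda_{-1}+2\lambda_0^2 .$$
They give $\lambda_0=\frac23$ and $\lambda_1=\frac76$, and hence $m_0$ and $m_1$. The first relation with $k=2$ and the second with $k=3$ combine to $27m_2=\lambda_1^2+12m_2$, which gives $m_2$.

Finally, $y(\frac12)=1+\lambda_0$ and $y(\frac32)=1+\lambda_0+\lambda_{-1}$. $\square$

**Theorem 10.** *There is exactly one distribution function $\Pi$ on $(0,\infty)$ for which*
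$$y(\nu)=1+\frac{4\sqrt{30}}{9\pi^{3/2}}\int_0^\infty x^{1/2}e^{x/3}\,\Pi(x)K_\nu(x)\,dx$$
*satisfies the difference equation (1) for $-\frac12<\nu<\frac12$. On the real interval where this integral converges, the equation $y(\nu)=2\nu$ has exactly two roots, $\nu_*$ and $\frac32$, with $\nu_*<\frac32$. The persistence exponent of twice-integrated Brownian motion is*
$$\theta=\frac{2\nu_*-1}4 .$$
*Moreover, $\Pi(x)\sim Cx^{2\theta}$ as $x\to0$ with some $C>0$, and*
$$\mathbb P\Big(\sup_{[0,T]}Y\le1\Big)\asymp T^{-\theta},\qquad T\ge1 .$$

*Proof.* Existence and uniqueness follow from Theorem 4, Lemma 5 and Theorem 6.

The function $y(\nu)-2\nu$ is strictly convex on the real interval of convergence, because $K_\nu(x)$ is strictly convex in $\nu$. By Lemmas 8 and 9, it vanishes at $\nu_*\le1$ and at $\frac32$. Hence it has no other real zeros, and both zeros are simple. The pole of $M$ at $\nu_*$ is therefore simple.

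Since $\Pi$ is concave, the function $t\mapsto e^t\Pi(e^{-t})$ is nondecreasing. Its Laplace transform is $M(\frac32-s)$, which converges for ${\rm Re}\,s>1-\alpha>0$. The only singularity of this transform on the boundary line is a simple pole at $s=1-\alpha$.

The Wiener–Ikehara theorem [13, Chapter III] applies under precisely these conditions and gives $e^t\Pi(e^{-t})\sim Ce^{(1-\alpha)t}$ with $C>0$. Thus $\Pi(x)\sim Cx^\alpha$. Lemma 7 now yields $S(T)\asymp T^{-\alpha/2}$, so $\theta=\alpha/2$. $\square$

## 6. Bounds for persistence exponent

Equation (5) gives a second exact relation for $\theta$, which is better suited to estimates.

**Proposition 11.** *The number $\nu_0:=\frac12-2\theta$ satisfies $\chi(\nu_0)+\frac92\nu_0^2=\frac98$.*

*Proof.* For $\nu_0<s<\frac12$, put $I(s)=\int_0^\infty x^{s-3/2}e^{-x}f\,dx$. By Theorem 10, $I(s)\to\infty$ as $s\downarrow\nu_0$.

Integrate (5) against $x^{s-1}e^{-x}$. After two integrations by parts, the left-hand side equals $(\frac14-s^2)I(s)+O(1)$. The boundary terms vanish because they are $O(x^{s-\nu_0})$ at zero. By (A3), the right-hand side equals
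$$\frac29\int_0^\infty x_2^{s-3/2}f(x_2)\,\Xi_s(x_2)\,dx_2,$$
where
$$\Xi_s(x_2)=2\int_0^\infty f_{5/2}(x_1)\Big(\frac{x_1}{x_1+x_2}\Big)^sK_s(x_1+x_2)\,\frac{dx_1}{x_1}.$$

Since $e^xK_s(x)$ is decreasing, $\Xi_s(x_2)\le e^{-x_2}\chi(s)$. By dominated convergence, $\Xi_s(x_2)\to\chi(\nu_0)$ as $(s,x_2)\to(\nu_0,0)$. The probability measures $I(s)^{-1}x^{s-3/2}e^{-x}f\,dx$ concentrate at zero as $s\downarrow\nu_0$. Dividing by $I(s)$ and passing to the limit gives $\frac14-\nu_0^2=\frac29\chi(\nu_0)$. $\square$

**Corollary 12.** $\;0.216<\theta<0.225$.

*Proof.* Put $\beta=\alpha(1-\alpha)$, where $\alpha=2\theta$. Proposition 11 says that $\chi(\nu_0)=\frac92\beta$.

Let $\xi$ have the law proportional to $e^{-2x/3}d\Pi$. By Lemma 9, $\mathbb E\xi=\frac14$ and $\mathbb E\xi^2=\frac{49}{240}$. The probability measure $\frac32\mu$ is the law of $V=\xi+\frac32\mathcal E$, where $\mathcal E$ is an independent standard exponential variable.

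Let $G$ and $B$ be independent, with the laws ${\rm Gamma}(1-\alpha)$ and ${\rm Beta}(\alpha,1-\alpha)$, and put $\sigma=GB/2$. The standard Laplace integral for $K_\nu$ gives
$$\frac{K_{\nu_0}(x)}{K_{1/2}(x)}=\mathbb E\Big(1+\frac G{2x}\Big)^{-\alpha}=\mathbb E\,\frac x{x+\sigma},\qquad\mathbb E\sigma^k=\frac{(\alpha)_k(1-\alpha)_k}{2^kk!}.$$
Let $\tau$ be the size-biased version of $\sigma$, taken independent of $V$. Then
$$\mathbb E\sigma=\frac\beta2,\qquad\mathbb E\tau=\frac{2+\beta}4,\qquad\frac{\mathbb E\tau^2}{\mathbb E\tau}=\frac{6+\beta}6 .$$

With $\rho:=\mathbb E\,\dfrac\tau{V+\tau}$, we obtain
$$\chi(\nu_0)=\int x\,\frac{K_{\nu_0}}{K_{1/2}}\,d\mu=\frac76-\frac\beta3(1-\rho),\qquad\text{hence}\qquad\beta=\frac7{29-2\rho}.$$
In particular, $\frac7{29}\le\beta\le\frac14$. Therefore $0.56<\mathbb E\tau\le\frac9{16}$ and $\mathbb E\tau^2/\mathbb E\tau\le\frac{25}{24}$. The Cauchy–Schwarz and Jensen inequalities in $\tau$ give
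$$0.56\;\mathbb E\,\frac1{V+25/24}\le\rho\le\mathbb E\,\frac{9/16}{V+9/16}.$$

Put $J(z)=\int_0^\infty e^{-t}(z+t)^{-1}dt=e^zE_1(z)$. Then $\mathbb E\,(V+c)^{-1}=\frac23\,\mathbb EJ\big(\frac23(c+\xi)\big)$. The series
$$E_1(z)=-\gamma_{\rm Euler}-\ln z-\sum_{k\ge1}\frac{(-z)^k}{k\cdot k!}$$
gives
$$J(\tfrac{31}{36})>0.658,\qquad J(\tfrac38)<1.086,\qquad J(\tfrac{331}{360})<0.631 .$$

Since $J$ is convex, $\rho\ge0.56\cdot\frac23J(\frac{31}{36})>0.245$.

Since $J'''<0$, the function $J(\frac38+\frac23\xi)$ lies below its quadratic interpolant with a simple node at $\xi=0$ and a double node at $\xi=\frac{49}{60}$. The law with masses $\frac{34}{49}$ and $\frac{15}{49}$ at these nodes has the same first two moments as $\xi$. Hence
$$\rho\le\tfrac38\Big(\tfrac{34}{49}J(\tfrac38)+\tfrac{15}{49}J(\tfrac{331}{360})\Big)<0.356 .$$

It follows that $0.2455<\beta<0.2475$. As $\alpha\le\frac12$, this implies $0.432<\alpha<0.45$. $\square$

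The enclosure contains the estimate $0.2202$ of [9]. Any approximate solution of (4) yields a further rigorous enclosure.

**Corollary 13.** *Let $\tilde\Pi$ and $N$ be as in Theorem 6, and let $\tilde\chi$ be the transform of $\tilde f_{5/2}$. For every $\nu\in[0,\frac12]$,*
$$\tfrac92\,\big|\nu^2-(\tfrac12-2\theta)^2\big|\le\big|\tilde\chi(\nu)+\tfrac92\nu^2-\tfrac98\big|+\sqrt{2\pi}\,\|N\| .$$
*The right-hand side can be made arbitrarily small with piecewise linear $\tilde\Pi$.*

*Proof.* By Theorem 6,
$$|\chi(\nu)-\tilde\chi(\nu)|\le2\,\|x^{1/2}(f-\tilde f)\|\,\|xK_{1/2}\|\le\sqrt{2\pi}\,\|N\| .$$
The function $\chi$ is increasing on $[0,\frac12]$, so the inequality follows from Proposition 11.

By (4) and (A4), $\Pi'$ belongs to $L^2(x^3e^{2x/3}dx)$. Approximate it, in this space and in $L^1$, by compactly supported step probability densities. The linear part of $N$ then converges in $L^2$ by construction. Its convolution part converges by (A4) and dominated convergence. Hence $\|N\|\to0$, and it remains to take $\nu$ close to $\nu_0$. $\square$

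## 7. Conclusion

We have reduced the persistence problem for twice-integrated Brownian motion to the scalar difference equation (1) and proved that this equation determines the exponent. Each part of the symmetry has played a separate role. Linear fractional transformations have identified the two sides of a touch point. Polynomial shifts have produced equation (4). Invariance under time translations has produced equation (5), and with it the rational moments of Lemma 9. By the universality theorem of [2], the same exponent governs twice-integrated centered random walks with exponential moments.

Several questions remain. We do not know whether the solution of (1) can be expressed in known special functions. We have proved $\Pi(x)\sim Cx^{2\theta}$, but for $S(T)$ we have only obtained two-sided bounds of the same order. For $m\ge3$, the symmetry acts on binary forms of degree $2m+1$, and a touch point carries $m-1$ variables. The argument of Section 3 should then lead to a quadratic equation for a function of several projective invariants. Its spectral analysis is the natural next step toward the exponents $\theta_m$.

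## A. Kontorovich–Lebedev convolution

The first two facts below are standard; see [21]. Macdonald's formula
$$\int_0^\infty e^{-Q}K_\nu(x)\,\frac{dx}x=2K_\nu(x_1)K_\nu(x_2)$$
and the full symmetry of $Q$ in $(x,x_1,x_2)$ give
$$\widehat{g*h}=\hat g\,\hat h,\qquad g*K_\nu=\hat g(\nu)K_\nu,\tag{A1}$$
whenever the integrals converge absolutely. By Schur's test with $K_0$, convolution with $g\ge0$ is bounded on $L^2(dx/x)$ if $\hat g(0)<\infty$. The Parseval identity is
$$\int_0^\infty gh\,\frac{dx}x=\frac1{2\pi^2}\int_0^\infty\hat g(i\tau)\,\hat h(i\tau)\,\tau\sinh\pi\tau\,d\tau .\tag{A2}$$

The transform is injective on signed measures $\varrho$ with $\int K_0\,d|\varrho|<\infty$. Indeed, $\int K_{i\tau}\,d\varrho$ is the cosine transform of the integrable function $t\mapsto\int e^{-x\cosh t}d\varrho$, so the uniqueness theorems for the Fourier and Laplace transforms apply.

With $P=x_1x_2$ and $\Sigma=x_1+x_2$, we have $x+Q=P/(2x)+x\Sigma^2/(2P)$. Hence, for real $s$,
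$$\int_0^\infty x^{s-1}e^{-x-Q}\,dx=2\,(P/\Sigma)^sK_s(\Sigma).\tag{A3}$$

Finally, for $f=\gamma e^{x/3}$, and hence for every $f$ with $0\le f\le\gamma e^{x/3}$,
$$(f_{3/2}*f_{1/2})(x)\le C\,(x^{1/2}+x)\,e^{-7x/9}.\tag{A4}$$
To see this, substitute $x_1=xue^t$ and $x_2=xue^{-t}$. Then $dx_1dx_2=2x^2u\,du\,dt$ and
$$Q-\tfrac13\Sigma=x\Big(\tfrac12\big(u-\tfrac23\cosh t\big)^2+\tfrac{16}9\sinh^2t+\tfrac79\Big).$$
The remaining weight $e^t$ can be replaced with $\cosh t$ by symmetry. Gaussian integration in $u$ and in $\sinh t$ gives (A4).
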